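# Bernoulli convolutions with rational ratio and continuous density

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\nu_\lambda$ be the law of $\sum_{j\ge0}x_j\lambda^j$, where the $x_j$ are independent and uniform on $\{0,1\}$. We prove that $\nu_{2/3}$ has an integrable Fourier transform, and hence a continuous density. This settles a question of Calkin, Davis, Delcourt, Engberg, Jacob and James on the growth of discrete Bernoulli convolutions. The same conclusion holds for every reduced fraction $\lambda=a/b\in(\frac12,1)$ such that $a\sin(\pi/2b)\ge1$, and in particular for all rationals in $[\frac23,1)$.

**Keywords:** Bernoulli convolutions, rational bases, Fourier transform, entropy, subspace theorem.

**AMS Classification:** 28A80, 42A38, 11A63, 11J87.

## 1. Introduction and statement of results

For $\frac12<\lambda<1$, let $\nu_\lambda$ be the law of $\sum_{j\ge0}x_j\lambda^j$, the digits $x_j\in\{0,1\}$ being independent and fair. Erdős [3] discovered in 1939 that this measure is singular when $1/\lambda$ is a Pisot number. In the other direction, Solomyak [8] proved that it has a square integrable density for almost all $\lambda$, and a continuous one for almost all $\lambda>1/\sqrt2$. Individual parameters are harder to handle. Garsia [5] obtained bounded densities for the reciprocals of certain algebraic integers, and Kittle and Kogler [6] obtained continuous densities for explicit parameters close to $1$.

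The simplest rational parameter, $\lambda=\frac23$, is a natural test case. It led Calkin *et al.* [1] to study the polynomials
$$\prod_{0\le j<n}\big(1+z^{2^j}\big)\big(1+z^{2^j3^{n-1-j}}\big),\tag{1·1}$$
whose $3^n$ coefficients have mean $(4/3)^n$, and to ask whether the largest coefficient has the same order. Shmerkin's work [7] gives the bound $\{4/3+o(1)\}^n$.

Very recently, Cheng, Fang, Ma and Zhang [2] proved that, for every rational $\lambda$, the measure $\nu_\lambda$ has a density belonging to $L^q$ for all finite $q$. They attribute the case $\lambda=\frac23$, $q=2$ to Banthia. Since $\nu_\lambda$ is the convolution of two dilates of $\nu_{\lambda^2}$, their theorem implies continuity for rational $\lambda>1/\sqrt2$. Below that value it leaves even boundedness undecided. Our purpose is to show that the density of $\nu_{2/3}$ is continuous, which answers the question of [1].

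The method applies to other rational ratios and to biased digits. Let $\nu_{\lambda,\varrho}$ denote the law obtained when $\mathbb P(x_j=1)=\varrho$. Writing $\mathrm e(x):=\mathrm e^{2\pi ix}$, we have
$$\widehat\nu_{\lambda,\varrho}(\xi)=\prod_{j\ge0}\{1-\varrho+\varrho\,\mathrm e(\lambda^j\xi)\}.$$
Define
$$\Lambda_p(b,\varrho):=\max_{x\in\mathbb R}\sum_{0\le k<b}\big|1-\varrho+\varrho\,\mathrm e(x+k/b)\big|^p .$$

**Theorem 1.1.** *Let $a$, $b$ be coprime integers with $a<b<2a$, and let $\lambda=a/b$. If*
$$a\sin(\pi/2b)\ge1,\tag{1·2}$$
*then $\widehat\nu_\lambda\in L^1(\mathbb R)$, so that $\nu_\lambda$ has a continuous density. This is the case for every rational $\lambda\in[\frac23,1)$.*

*Moreover, $|\widehat\nu_{\lambda,\varrho}|^p$ is integrable whenever $p>0$, $0<\varrho<1$ and $\Lambda_p(b,\varrho)<a$.*

The quantity $b\sin(\pi/2b)$ equals $\frac32$ for $b=3$ and increases to $\pi/2$. Thus (1·2) holds for $\lambda\ge\frac23$, with equality at $\frac23$. It also holds, for instance, at $\frac9{14}$. If a fraction exceeding $2/\pi\approx0.63662$ fails (1·2), then it lies within $1/2b^2$ of $2/\pi$, and so it is a convergent of that number. We obtain no continuity result for $\lambda<2/\pi$, and our constants are not effective.

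Let $f$ be the density of $\nu_{2/3}$. The coefficient of $z^m$ in (1·1) counts the words $(x_j)_{j<n}$ such that $0\le m-3^{n-1}\sum_{j<n}x_j(2/3)^j<2^n$. All the series beginning with these words have their sums in one interval of length $6(2/3)^n$. Hence *the largest coefficient of* (1·1) *lies between $(4/3)^n$ and $6\|f\|_\infty(4/3)^n$.*

The plan of the proof comes from the treatment of the case $p=2$ in [2]. One first proves a subexponential bound for the frequencies of size $\lambda^{-n}$. The subspace theorem then shows that the progression $(\lambda^j\xi)_j$ often strays from the integers, and an entropy argument replaces $n$ by the number of these excursions. Sums of shifted copies, on which we rely for this last step, also occur in [2] and [9].

In [2], the first step rests on Shmerkin's dimension formula, the weight being the squared modulus of the Fourier transform of a probability measure. The weight $|\cos\pi x|$ is not of this form, since it has negative Fourier coefficients. Our main new ingredient, in §2·2, is a substitute which needs no such positivity. It transposes Shmerkin's argument on $L^q$ norms [7] to the frequency side, working modulo $a^n$. We use no result of [2]. The two external tools are theorems of Shmerkin and of Evertse, stated where they are needed.

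## 2. Proof

### 2·1. Reduction

Note that $a\ge2$ and $b\ge3$. Put $\beta:=1/\lambda<2$, let $r$ be the least integer with $\lambda^r\le\frac1{16}$, and let $\|x\|$ be the distance from $x$ to $\mathbb Z$. For $0<t<1$, set
$$w(x):=\{1-4\varrho(1-\varrho)\sin^2\pi x\}^{p/2},\qquad \psi(x):=-\tfrac12tp\log\{1-4t\varrho(1-\varrho)\sin^2\pi x\}.$$
Thus $|\widehat\nu_{\lambda,\varrho}(\xi)|^p=\prod_{j\ge0}w(\lambda^j\xi)$. The first assertion of the theorem corresponds to $w(x)=|\cos\pi x|$. The function $\psi$ is smooth, even, non-negative and $1$-periodic, with $\psi(0)=0$. We have $w^t\le\mathrm e^{-\psi}$, and $\mathrm e^{-\psi}\to w$ uniformly as $t\to1$.

Define
$$\Psi_n(x):=\sum_{1\le j\le n}\psi(\lambda^jx),\qquad W_n:=\mathrm e^{-\Psi_n},\qquad \Psi:=\Psi_\infty,\qquad\kappa(x):=\sum_{j\ge1}\|\lambda^jx\|.$$
Then $W_n$ has period $b^n$, and
$$W_n\le1,\qquad W_{n+h}(x)=W_n(x)W_h(\lambda^nx),\qquad \Psi_n(x)-\Psi_n(y)\ll|x-y|.\tag{2·1}$$
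Unless otherwise indicated, implied constants depend only on $a$, $b$ and $\psi$.

We first choose $t$ so that
$$\sum_{0\le m<b^n}W_n(m)\ll a^n.\tag{2·2}$$
For continuous $1$-periodic functions $f$ and $g$, consider the $1$-periodic function
$$T_gf(x):=\sum_{0\le m<b}(gf)\big(\lambda(x+m)\big)=\sum_{0\le k<b}(gf)(\lambda x+k/b).$$
We claim that $\max T_w^21<a^2$. This is clear if $\Lambda_p(b,\varrho)<a$. If $w(x)=|\cos\pi x|$ and (1·2) holds, we use the identity
$$\sum_{0\le k<b}w\big(y-\tfrac12+k/b\big)=\frac{\cos(\pi y-\pi/2b)}{\sin(\pi/2b)}\qquad(0\le y\le1/b).$$
It shows that $T_w1\le a$, with equality on at most one class modulo $1/a$. The $b\ge3$ points $\lambda x+k/b$ are pairwise incongruent modulo $1/a$, and $w$ vanishes at no more than one of them. Hence $T_w^21(x)<a^2$ for every $x$, and the claim follows by compactness.

We now fix $t$ so close to $1$ that $T_g^21\le a^2$ for $g=\mathrm e^{-\psi}$. Since
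$$W_n(x+m+bm')=g\big(\lambda(x+m)\big)\,W_{n-1}\big(\lambda(x+m)+am'\big)$$
and $(a,b)=1$, induction gives $T_g^n1(x)=\sum_{0\le m<b^n}W_n(x+m)$. This proves (2·2).

The rest of the paper shows that
$$\sum_{m\ge1}\mathrm e^{-\Psi(m)-\varepsilon\kappa(m)}<\infty\qquad(\varepsilon>0).\tag{2·3}$$
Let us check that this suffices. Put $\kappa_2(x):=\sum_{j\ge1}\|\lambda^jx\|^2$. For some $c>0$ we have $w(x)^{1-t}\le\mathrm e^{-c\|x\|^2}$, whence $|\widehat\nu_{\lambda,\varrho}|^p\le\mathrm e^{-\Psi-c\kappa_2}$. The exponent is even and Lipschitz, so we need only show that $\kappa(m)\ll\kappa_2(m)$ for integers $m$.

Let $\delta_j$ be the difference between $\lambda^jm$ and a nearest integer. As $b\delta_{j+1}-a\delta_j\in\mathbb Z$, we have $\delta_{j+1}=\lambda\delta_j$ whenever $|\delta_j|$ and $|\delta_{j+1}|$ are both less than $1/(a+b)$. In all cases, therefore,
$$|\delta_{j+1}|\le\lambda|\delta_j|+(a+b)^2(\delta_j^2+\delta_{j+1}^2).$$
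Since $\delta_0=0$, summing over $j$ gives the required bound.

### 2·2. Sums over intervals

For $y\in\mathbb Z$, put
$$S_n(y):=\sum_{y\le\lambda^nm<y+1}W_n(m),\qquad S_n^*:=\max_yS_n(y).$$
The function $S_n$ has period $a^n$, and its mean value is bounded by (2·2). We shall prove that
$$\log S_n^*=o(n)\qquad(n\to\infty).\tag{2·4}$$

Split the sum $S_{n+h}(y)$ according to the value of $z=\lfloor\lambda^nm\rfloor$. By (2·1), we get
$$S_{n+h}(y)\ll\sum_{z\in\mathbb Z}\mu_y(z)S_n(z),\qquad\text{where }\ \mu_y(z):=W_h(z)\,\mathbf 1_{\{|\lambda^hz-y|<1\}}.$$
We have $\|\mu_y\|_1\le S_h(y-1)+S_h(y)$ and $\mu_{y+a^hu}(z+b^hu)=\mu_y(z)$. Moreover, $b^hu$ runs through all residues modulo $a^n$ when $u$ does. For $q>1$, the means
$$A_q(n):=\Big(\frac1{a^n}\sum_{y\bmod a^n}S_n(y)^q\Big)^{1/q}$$
therefore satisfy
$$A_q(n+h)\ll\bigg\{\frac1{a^{h}}\sum_{0\le y<a^h}\frac1{a^n}\sum_{v\bmod a^n}\Big(\sum_z\mu_y(z)S_n(v+z)\Big)^q\bigg\}^{1/q}.\tag{2·5}$$
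In particular, $S^*_{n+h}\ll S_n^*S_h^*$ and $A_q(n+h)\ll A_q(n)A_q(h)$. Hence $(\log S_n^*)/n$ and $(\log A_q(n))/n$ tend to limits $\sigma$ and $\sigma_q$, with
$$0\le\sigma\le\log\beta<1,\qquad\sigma-(\log a)/q\le\sigma_q\le\sigma.$$

Suppose that $\sigma>0$. Put $\alpha:=\sigma/\log a\le1$, and fix $q$ such that $\sigma_q>(1-\alpha/4)\sigma$. We use Shmerkin's inverse theorem [7, Theorem 2.1] in the following weakened form, written in terms of integers.

*Let $q>1$, $\varepsilon>0$ and $D_0\ge1$. There exist an integer $D\ge D_0$ and $\eta>0$ such that the following holds for all large $k$, with $N:=2^{kD}$. Let $f,g\ge0$ be non-zero functions on $\mathbb Z$, each supported in $N/2$ consecutive integers, such that $\|f*g\|_q\ge N^{-\eta}\|f\|_q\|g\|_1$. Then there are sets $A\subset\operatorname{supp}f$, $B\subset\operatorname{supp}g$, $\mathcal S\subset\{0,\dots,k-1\}$ and an integer $z_0$ such that:*

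(i) *$\max_Af\le2\min_Af$, $\ \|f\mathbf 1_A\|_q\ge N^{-\varepsilon}\|f\|_q$, and $|A|\ge2^{(1-\varepsilon)D|\mathcal S|}$;*

(ii) *$\|g\mathbf 1_B\|_1\ge N^{-\varepsilon}\|g\|_1$;*

(iii) *if the intervals $z_0+2^{sD}[i,i+1)$ $(i\in\mathbb Z)$ are called cells of rank $s$, then, for $0\le s<k$ with $s\notin\mathcal S$, each cell of rank $s+1$ contains at most one cell of rank $s$ meeting $B$.*

We take $\varepsilon:=\alpha\sigma/10$ and $D_0$ large. From here to the end of the subsection, constants implied by $\ll$, $\asymp$ and $O$ may depend on these choices. Given a large $n$, let $h$ and $k$ be minimal such that $\beta^h\ge a^n$ and $N\ge10a^n$. Then $N\asymp a^n\asymp\beta^h$.

Fix $y$, and put $f:=S_n\mathbf 1_{[0,5a^n)}$ and $g(z):=\mu_y(-z)\le W_h(z)$. The support of $g$ lies in $4a^n$ consecutive integers. Thus $f*g(v)$ equals the inner sum of (2·5) on a complete set of residues $v$. We claim that
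$$\|f*g\|_q\le N^{-\eta}\|f\|_q\|g\|_1\qquad\text{or}\qquad\|g\|_1\ll\mathrm e^{(1-3\alpha/10)\sigma h}.\tag{2·6}$$

Assume that the first inequality fails, so that the inverse theorem applies. By (i), we have $\min_Af\ge\frac12N^{-\varepsilon}A_q(n)\gg N^{3\alpha/4-\varepsilon}$. Since $\|f\|_1\ll N$ by (2·2), it follows that $|A|\ll N^{1+\varepsilon-3\alpha/4}$. The last part of (i) then gives, for large $n$,
$$|\mathcal S|\le(1-\alpha/2)k.$$

Put $d:=D\log2/\log\beta$ and $j_s:=\lfloor sd\rfloor$. Let $F_s$ be the maximum of $\sum_{z\in B\cap I}W_{j_s}(z)$ over the cells $I$ of rank $s$, so that $F_0\le1$. By (2·1),
$$F_{s+1}\le F_s\max_{I'}\sum_{I\subset I',\ I\cap B\ne\varnothing}\ \sup_{z\in I}W_{j_{s+1}-j_s}(\lambda^{j_s}z),$$
where $I'$ and $I$ are cells of ranks $s+1$ and $s$. If $s\notin\mathcal S$, the sum is at most $1$, by (iii). For any $s$, the intervals $\lambda^{j_s}I$ are disjoint, have lengths in $[1,2)$, and lie in an interval of length less than $2\beta^{j_{s+1}-j_s}$. Choosing an integer in each, we see that the sum is at most $CS^*_{j_{s+1}-j_s}$, with $C$ independent of $D$. This is at most $\mathrm e^{(1+\alpha/10)\sigma d}$ when $D_0$ is large enough.

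Now $kd=h+O(1)$, and $B$ meets at most two cells of rank $k$. Using (ii), we obtain
$$\|g\|_1\ll N^\varepsilon F_k\ll\mathrm e^{\varepsilon h+(1+\alpha/10)(1-\alpha/2)\sigma h},$$
which proves (2·6).

Inserting (2·6) into (2·5) yields
$$A_q(n+h)\ll\big\{N^{-\eta}A_q(h)+\mathrm e^{(1-3\alpha/10)\sigma h}\big\}A_q(n).$$
By the choice of $q$, the expression in braces is $\ll\mathrm e^{(\sigma_q-c)h}$ for some $c>0$. As $h\asymp n$, this contradicts the definition of $\sigma_q$. Hence (2·4) holds.

### 2·3. A Diophantine estimate

Put $\gamma:=1/(12\log b)$. We prove the following statement.

(D) *For each integer $R\ge8/\gamma$, there is an $\ell_0$ with the following property. If $\ell\ge\ell_0$ is a multiple of $R$ and $\frac14\beta^\ell\le|x|\le\beta^{2\ell}$, then at least $\gamma R$ of the intervals $[i\ell/R,(i+1)\ell/R)$, $0\le i<2R$, contain an integer $j$ such that $\|\lambda^jx\|\ge1/(a+b)$.*

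Let $\varpi$ be a prime factor of $a$, and let $y^*$ denote the largest divisor of $y$ coprime to $ab$. We need a special case of a theorem of Evertse [4, Theorem 2], which rests on the subspace theorem.

*If $\eta>0$ and no non-empty subsum of the integers $y_1,\dots,y_K$ vanishes, then*
$$y_1^*\cdots y_K^*\,|y_1+\dots+y_K|_\varpi\gg_{K,\eta}\max_i|y_i|_\varpi\,\big(\max_i|y_i|\big)^{-\eta}.\tag{2·7}$$

Put $v:=\ell/R$, which we may assume is at least $r$, and put $n:=(2R+1)v$. Let $m_j$ be an integer nearest to $\lambda^jx$, and let $d_j:=am_j-bm_{j+1}$. Then $|d_j|\le b$. Moreover $d_j=0$ if $\|\lambda^jx\|$ and $\|\lambda^{j+1}x\|$ are both less than $1/(a+b)$. Since $m_n=0$, we have $am_0=\sum_{j<n}d_j\beta^j$, that is,
$$a^{n+1}m_0=\sum_{0\le i\le2R}y_i,\qquad y_i:=\sum_{iv\le j<(i+1)v}d_jb^ja^{n-j}=b^{iv}a^{n-(i+1)v}z_i.$$
Here $z_i$ is an integer with $|z_i|\le b^{2v}$, and $y_i\ll a^n\beta^{(i+1)v}\le b^{3\ell}$.

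If the conclusion of (D) fails, at most $2\gamma R+2$ of the $y_i$ are non-zero. Delete vanishing subsums until none is left. Since $|m_0|\gg\beta^\ell$, some remaining index satisfies $(i+1)v\ge\ell-O_R(1)$. For this index,
$$|y_i|_\varpi\gg_R|a|_\varpi^n\,2^\ell b^{-2v}.$$
On the other hand, $|a^{n+1}m_0|_\varpi\le|a|_\varpi^n$, and each remaining term has $y_i^*\le b^{2v}$. Applying (2·7) with $\eta=\gamma$, we get
$$2^\ell\ll_Rb^{2v(2\gamma R+3)+3\gamma\ell}\le b^{8\gamma\ell}=\mathrm e^{2\ell/3}.$$
This is false for large $\ell$, and (D) follows.

### 2·4. Coding

Fix $0<\delta<1$. Let $J$ be a power of $2$, large in terms of $\delta$, and let $X$ be any random integer with values in $[\beta^{J/2},\beta^J)$. Denoting Shannon entropy by $H$, we shall prove that
$$H(X)\le\mathbb E\,\Psi(X)+O\big(\delta\,\mathbb E\,\kappa(X)\big)+O_\delta(1),\tag{2·8}$$
uniformly in $J$ and in the law of $X$.

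We describe $X$ by digits $c_j$ adapted to its law. Let $\mathcal F_j$ be the algebra generated by the $c_i$ with $i\ge j$. For $j\ge J$, put $c_j:=0$. For $j=J-1,\dots,0$ in turn, let $m_j$ be the least median of $X$ conditionally on $\mathcal F_{j+1}$, and put
$$c_j:=\big\lfloor\lambda^j(X-m_j)+\tfrac12\big\rfloor.$$
Each atom of $\mathcal F_j$ consists of consecutive values of $X$ and has diameter less than $\beta^j$. Hence $|c_j|\le2$, and $\mathcal F_0$ determines $X$.

By a *block* we mean an interval $I=[u,u+\ell)$, where $\ell$ is a power of $2$ and $u\ge0$ is a multiple of $\ell$. We say that $I$ is *marked* if $c_j\ne0$ for some $j\in I$. Let $X'$ be a copy of $X$, conditionally independent given $\mathcal F_{u+\ell}$. Then
$$\mathbb P(I\text{ is marked})\le2\,\mathbb P\big(|X-X'|\ge\tfrac14\beta^u\big).\tag{2·9}$$
Indeed, let us work on one atom of $\mathcal F_{u+\ell}$, and call $\omega$ the conditional probability of the event on the right. We may assume that $\omega<\frac12$. Some open interval $G$ of length $\frac12\beta^u$ then contains $X$ with probability at least $1-\omega>\frac12$. By descending induction on $j\in I$, the values in $G$ belong to a single atom of $\mathcal F_{j+1}$, the median of that atom lies in $G$, and so $c_j=0$ on $G$. This proves (2·9).

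Let $B_\ell$ be $1$ plus the expected number of marked blocks of length $\ell$ not containing $0$. We claim that there is a power of two $\ell_0\ge2$, depending on $\delta$ but not on $J$ or $X$, such that
$$\sum_{\ell_0\le\ell<J}B_\ell\le\delta\,\mathbb E\,\kappa(X),\tag{2·10}$$
where $\ell$ runs through powers of $2$.

Say that an integer $m$ *occupies* a block if $\|\lambda^jm\|\ge1/(2a+2b)$ for some $j$ in that block. Let $N_\ell(m)$ be the number of occupied blocks of length $\ell$. Then $N_\ell(m)\le N_1(m)\ll\kappa(m)$. Choose a power of two $R\ge8/\gamma$, and let $\ell_0\ge R$ be as in (D). For a block $I$ of length $\ell\ge\ell_0$, let $\Delta_I(m)$ be one less than the number of occupied sub-blocks of length $\ell/R$, or $0$ if there are none. Thus
$$\sum_{|I|=\ell}\Delta_I=N_{\ell/R}-N_\ell.$$

Let $I=[u,u+\ell)$ with $u\ge\ell$, and put $I^-:=[u-\ell,u)$. When $|X-X'|\ge\frac14\beta^u$, we may apply (D) to $x=\lambda^{u-\ell}(X-X')$. At least $\gamma R$ sub-blocks of $I^-\cup I$ are then occupied by $X$ or by $X'$, so that
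$$(\Delta_I+\Delta_{I^-})(X)+(\Delta_I+\Delta_{I^-})(X')\ge\gamma R-4\ge\tfrac12\gamma R.$$
By (2·9), the probability that $I$ is marked is at most $(8/\gamma R)\,\mathbb E(\Delta_I+\Delta_{I^-})(X)$.

If $\ell<J$, we may also apply (D) to $x=\lambda^{u-\ell}X$, where $u\ge\ell$ is the multiple of $\ell$ such that $\beta^u\le X<\beta^{u+\ell}$. This shows that $(N_{\ell/R}-N_\ell)(X)\ge\frac12\gamma R$ always. Altogether,
$$B_\ell\le\frac{18}{\gamma R}\,\mathbb E\,(N_{\ell/R}-N_\ell)(X)\qquad(\ell_0\le\ell<J).$$
The sum over $\ell$ telescopes and is $\ll R^{-1}\log R\ \mathbb E\,\kappa(X)$. Taking $R$ large gives (2·10).

Now put $L:=\ell_0^2$, and assume that $J>L$. For a block $I=[u,u+L)$, let $\chi_I$ be the indicator of the event that $I$ is marked, and set
$$\vartheta_I:=H(\chi_I\mid\mathcal F_{u+L})+\mathbb P(\chi_I=1)\log L.$$
Then
$$\sum_{|I|=L}\vartheta_I\le5\delta\,\mathbb E\,\kappa(X).\tag{2·11}$$
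Indeed, by the chain rule, the first terms add up to at most the entropy of the family $(\chi_I)$. This family has a prefix-free description: one bit says whether $[0,J)$ is marked, and then, for each marked block of length in $(L,J]$, two bits say which of its halves are marked. The mean length of the description is at most $3\sum_{L\le\ell<J}B_\ell$. The second terms add up to at most $B_L\log L\le2\sum_{\ell_0\le\ell\le L}B_\ell$, since $B_\ell$ is non-increasing. Thus (2·11) follows from (2·10).

### 2·5. Superposition

We now prove (2·8) by applying (2·4) to a sum of independent dilates of $X$. The number of summands will be large enough to absorb the error in (2·4), but small enough for each summand to be almost recoverable from the sum.

Put $\tau:=\delta/32L^3$. By (2·4), we may fix a multiple $n\ge r$ of $L$ such that
$$1+\log S_n^*\le\delta\tau n.\tag{2·12}$$
Write
$$h_j:=H(c_j\mid\mathcal F_{j+1}),\qquad\kappa_j:=\mathbb E\,\|\lambda^jX\|,\qquad\psi_j:=\mathbb E\,\psi(\lambda^jX).$$
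Given an integer $k\ge0$, set
$$K_k:=2^{-k}+\sum_{kn\le j<(k+3)n}\kappa_j,\qquad M:=\lceil\tau n/K_k\rceil.$$
Let $s$ be independent of $X$ and uniform on the multiples of $L$ in $[kn,(k+1)n)$. For $0\le j\le n+r$ we have $\mathbb E\,\kappa_{s+j}\le LK_k/n$, whence
$$(M-1)\,\mathbb E\,\kappa_{s+j}\le L\tau,\qquad M\,\mathbb E\,\kappa_{s+j}\le1.\tag{2·13}$$

Take independent copies $(X_i,s_i)$,  $1\le i\le M$, of $(X,s)$, and put
$$Z:=\sum_{i\le M}\lambda^{s_i}X_i,\qquad Y_i:=\big(c_j(X_i)\big)_{s_i\le j<s_i+n}.$$
Let $\mathcal G$ be generated by all the $s_i$ and all the digits $c_j(X_i)$ with $j\ge s_i+n$. The $Y_i$ are conditionally independent given $\mathcal G$. By subadditivity of entropy and by symmetry, it follows that
$$H(\lfloor Z\rfloor\mid\mathcal G)\ge M\big\{H(Y_1\mid\mathcal G)-H(Y_1\mid\lfloor Z\rfloor,\mathcal G)\big\}.\tag{2·14}$$
Here $H(Y_1\mid\mathcal G)=\mathbb E\sum_{s\le j<s+n}h_j$. We estimate the other two entropies in turn.

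*The entropy of the sum.* Put $U:=\lfloor\lambda^n\lfloor Z\rfloor\rfloor$, and let primes denote conditionally independent copies given $\mathcal G$. Since $|X_i-X_i'|<\beta^{s_i+n}$, we have
$$\lambda^{s_i+n+r}|X_i-X_i'|\le\|\lambda^{s_i+n+r}X_i\|+\|\lambda^{s_i+n+r}X_i'\|.$$
Thus $\mathbb E\,|U-U'|\ll1$, by (2·13). An integer-valued variable with bounded first absolute moment has bounded entropy, so $H(U\mid\mathcal G)\le H(U-U')\ll1$. Next, Jensen's inequality gives
$$H(\lfloor Z\rfloor\mid U)\le\mathbb E\,\Psi_n(\lfloor Z\rfloor)+\log S_n^*.$$
Finally, since $\psi$ is smooth and $\psi(0)=0$, we have $\psi(x+y)=\psi(x)+\psi(y)+O(\|x\|\,\|y\|)$. By independence and (2·13), for $1\le j\le n$,
$$\mathbb E\,\psi(\lambda^jZ)\le M\,\mathbb E\,\psi_{s+j}+O\big(M(M-1)(\mathbb E\,\kappa_{s+j})^2\big)\le M\,\mathbb E\,\{\psi_{s+j}+O(\delta\kappa_{s+j})\}.$$
Collecting these estimates, and using (2·1) and (2·12), we obtain
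$$\frac1MH(\lfloor Z\rfloor\mid\mathcal G)\le\mathbb E\sum_{s<j\le s+n}\psi_j+O(\delta K_k).\tag{2·15}$$

*Recovering one summand.* We show that
$$H(Y_1\mid\lfloor Z\rfloor,\mathcal G)\ll\mathbb E\sum_{I\subset[s,s+n),\ |I|=L}\vartheta_I.\tag{2·16}$$
Fix the value $s$ of $s_1$, and let $c_j$, $\mathcal F_j$ and $\chi_I$ refer to $X_1$. By the chain rule, it suffices to prove that
$$H\big((c_j)_{j\in I}\mid\mathcal F_{u+L},\lfloor Z\rfloor\big)\ll\vartheta_I\tag{2·17}$$
for each block $I=[u,u+L)\subset[s,s+n)$.

The variable $V:=Z-\lambda^sX_1$ is independent of $X_1$. So is the event
$$\mathcal E:=\big\{\|\lambda^{j-s}V\|\le\tfrac1{16}\ \text{ for all }\ u+r\le j\le u+L+r\big\}.$$
By (2·13) and Markov's inequality, $\mathcal E$ fails with probability at most $16(L+1)L\tau\le1/L$.

Suppose that $\mathcal E$ holds. Let $m$ and $m'$ be two values of $X_1$ compatible with $\mathcal E$, with a given value of $\lfloor Z\rfloor$, and with a given atom of $\mathcal F_{u+L}$. Then $\|\lambda^j(m-m')\|\le\frac14$ for $u+r\le j\le u+L+r$. The stronger inequality $|\lambda^j(m-m')|\le\frac14$ holds for the largest of these $j$. Since $\beta<2$, it extends to the whole range by descending induction. Hence $X_1$ is confined to a known interval $G$ of length $\frac14\beta^{u+r}$.

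Let us count the sub-atoms of the given atom that meet $G$, as $j$ decreases from $u+L$ to $u$. As long as $j\ge u+r$, an atom of $\mathcal F_{j+1}$ contained in $G$ is not split by $c_j$. At most two other atoms meet $G$, and each yields at most two pieces meeting $G$. The count thus increases by at most $2$ at each of these steps. Each of the remaining steps, of which there are at most $r$, multiplies it by at most $5$. There are therefore at most $5^r(2L+1)$ possibilities for $(c_j)_{j\in I}$.

To bound the entropy in (2·17), first reveal $\chi_I$. If $\chi_I=0$, the digits are known. Otherwise, reveal whether $\mathcal E$ holds. As $\mathcal E$ is independent of $\chi_I$, we obtain the upper bound
$$H(\chi_I\mid\mathcal F_{u+L})+\mathbb P(\chi_I=1)\Big\{\log2+\log\big(5^r(2L+1)\big)+\frac1L\log 5^L\Big\}\ll\vartheta_I.$$
This proves (2·17), and hence (2·16).

We now insert (2·15) and (2·16) into (2·14), divide by $M$, and sum over $k\ge0$. Every multiple $s\ge0$ of $L$ occurs once, with weight $L/n$. An index $j$ belongs to at most $n/L$ of the intervals $[s,s+n)$, and to exactly $n/L$ of them if $j\ge n$. Therefore
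$$\sum_{j\ge n}h_j\le\mathbb E\,\Psi(X)+O\Big(\sum_{|I|=L}\vartheta_I+\delta\sum_{k\ge0}K_k\Big).$$
We have $\sum_kK_k\le2+3\,\mathbb E\,\kappa(X)$ and $H(X)\le n\log5+\sum_{j\ge n}h_j$. Together with (2·11), this proves (2·8).

### 2·6. Conclusion

Let $\varepsilon>0$. Choose $\delta\le\varepsilon/2$ so small that the first error term in (2·8) is at most $\frac12\varepsilon\,\mathbb E\,\kappa(X)$. Apply (2·8) with $\mathbb P(X=m)$ proportional to $\mathrm e^{-\Psi(m)-\varepsilon\kappa(m)/2}$. This gives
$$\log\sum_{\beta^{J/2}\le m<\beta^J}\mathrm e^{-\Psi(m)-\varepsilon\kappa(m)/2}=H(X)-\mathbb E\,\Psi(X)-\tfrac12\varepsilon\,\mathbb E\,\kappa(X)\le O_\varepsilon(1).$$
Since $B_\ell\ge1$, inequality (2·10) applied to a constant variable shows that $\delta\kappa(m)\ge\log(J/\ell_0)$ in the same range. Hence
$$\sum_{\beta^{J/2}\le m<\beta^J}\mathrm e^{-\Psi(m)-\varepsilon\kappa(m)}\ll_\varepsilon\frac1J.$$
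Summing over the large powers $J$ of $2$ gives (2·3), and completes the proof of Theorem 1.1. $\square$
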